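\documentclass[12pt, reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\res}{\mathrm{Res}}
\newcommand{\pres}{{}'\mathrm{Res}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\hc}{\mathrm{hc}}
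\newcommand{\ch}{\mathrm{ch}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\pD}{{}^{\mathrm p}D}
\newcommand{\pH}{{}^{\mathrm p}H}
\newcommand{\git}{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On modular character sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the simple character sheaves with coefficients in $\Fbar_\ell$ on a connected reductive group of arbitrary characteristic, and show that their category can be computed over the complex numbers. Over a finite field, we prove that those fixed by Frobenius are as numerous as the irreducible $\ell$-modular representations of the group of rational points.
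\end{abstract}

\maketitle

\section{Introduction}

\subsection{Springer correspondences and character sheaves}

Let $G$ be a connected reductive algebraic group. Lusztig's generalized Springer correspondence~\cite{L84} sorts the simple equivariant perverse $\Qbar_\ell$-sheaves on the unipotent variety of $G$ into induction series. It was the entry point to his theory of character sheaves~\cite{L85}, which does the same for a class of perverse sheaves on the whole of $G$. If $G$ is defined over a finite field, with Frobenius morphism $F$, the characteristic functions of the $F$-stable character sheaves form a basis of the class functions on $G^F$, see~\cite[Theorem~25.2]{L85} and~\cite{L12}. In particular these sheaves are as numerous as the irreducible characters of $G^F$.

For coefficients of positive characteristic, a generalized Springer correspondence was constructed by Achar--Henderson--Juteau--Riche~\cite{AHJR1,AHJR2,AHJR3}, following Juteau~\cite{Ju}, and was extended to disconnected complex groups by Psaromiligkos--Riche~\cite{PR}. The long-term aim of this work is a theory of \emph{modular character sheaves}. The survey~\cite[\S 1]{AHJR4} lists what such a theory should contain: a category stable under parabolic induction and restriction, induction series, and a relation with the modular representations of $G^F$. It leaves open both the definition and the role of Frobenius. The difficulty is that the decomposition theorem fails, and that the Fourier transform which replaces it on the Lie algebra has no counterpart on the group. Passing to the Lie algebra also excludes groups in bad characteristic.

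In this paper we construct such a theory, with no restriction on the characteristic of the group or on that of the coefficients, except that they are different.

\subsection{Statement}

Let $G$ be defined over an algebraically closed field $\bK$ of characteristic $p\geq 0$, let $\ell\neq p$ be a prime, and set $\bk=\Fbar_\ell$. We call \emph{character sheaf} a $G$-equivariant perverse $\bk$-sheaf on $G$ whose composition factors all occur in the $\bk$-versions of Lusztig's complexes $K_w^{\cK}$. Two equivalent definitions are given in Theorem~\ref{thm:def}. Character sheaves are stable under parabolic induction and restriction, so there is a notion of cuspidality. Each simple character sheaf has a \emph{central character}, which is a Weyl group orbit of Kummer sheaves on a maximal torus.

A \emph{cuspidal datum} is a pair $(L,C)$, where $L$ is a Levi subgroup of $G$ and $C$ is a simple cuspidal character sheaf on $L$. Its \emph{induction series} is the set of simple quotients of the sheaf induced from $C$. Our first result is the classification of the simple objects.

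\begin{theorem}
\label{thm:A}
\begin{enumerate}
\item The induction series of the conjugacy classes of cuspidal data form a partition of the set of simple character sheaves on $G$.
\item The series of $(L,C)$ is in canonical bijection with the set of simple modules over a twisted group algebra of the stabilizer of $C$ in $\rN_G(L)/L$.
\item A cuspidal equivariant perverse sheaf is a character sheaf if and only if it is monodromic for $\rZ(G)^\circ$. If $G$ is semisimple, the simple cuspidal character sheaves correspond bijectively to the conjugacy classes of pairs $(s,\xi)$, where $s$ is an isolated semisimple element and $\xi$ is a simple cuspidal $\rZ_G(s)$-equivariant perverse sheaf on the unipotent variety of $\rZ_G(s)^\circ$.
\end{enumerate}
\end{theorem}

The groups $\rZ_G(s)$ are disconnected in general, and over $\bC$ the objects $\xi$ are exactly the cuspidal pairs studied in~\cite{PR}. The proof of Theorem~\ref{thm:A} also gives a modular generalized Springer correspondence for possibly disconnected groups in \emph{every} characteristic, see Theorem~\ref{thm:series}.

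The second result reduces all characteristics to the complex case.

\begin{theorem}
\label{thm:B}
Let $p\neq\ell$ be a prime, and let $G_{\bC}$ and $G_{\Fbar_p}$ be groups with the same root datum. Nearby cycles give an equivalence from the category of character sheaves on $G_{\bC}$ whose central characters have order prime to $p$ to the category of all character sheaves on $G_{\Fbar_p}$. It extends to the corresponding subcategories of the equivariant derived categories, and commutes with parabolic induction and restriction.
\end{theorem}

In particular, the cuspidal pairs in bad characteristic $p$ come from the complex cuspidal pairs of the centralizers of elements of $p$-power order, see Corollary~\ref{cor:badchar}.

The third result is the link with finite groups.

\begin{theorem}
\label{thm:C}
Assume that $\bK=\Fbar_p$, and let $F:G\to G$ be a Frobenius morphism. Then the number of $F$-stable simple character sheaves on $G$ equals the number of irreducible $\bk$-representations of $G^F$.
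\end{theorem}

This holds for all $G$, all finite fields and all $\ell\neq p$. It is an equality of numbers: we do not construct a bijection, and the example in~\S\ref{ss:SL2} shows that trace functions on $\ell$-regular elements cannot explain it. We also do not compute the cocycles in Theorem~\ref{thm:A}.

\begin{remark}
For $\Qbar_\ell$-coefficients, the analogues of Theorems~\ref{thm:A} and~\ref{thm:C} are due to Lusztig, whose classification also shows that the parameters of character sheaves essentially do not depend on $p$. Categories of character sheaves with modular coefficients appear, as traces of Hecke categories, in work of Eteve~\cite{Et}.

Several of our tools are borrowed. The horocycle transform was introduced in this context by Mirkovi\'c--Vilonen~\cite{MV} and Ginzburg~\cite{Gi}. The reduction to elements of minimal length follows Deligne--Lusztig~\cite{DL} and He~\cite{He}. The formal part of Section~\ref{sec:series} is modelled on~\cite{GHM,AHJR3,PR}. The exchange of two commuting elements in Section~\ref{sec:Frobenius} is the operation behind Lusztig's nonabelian Fourier transform, see also~\cite{ACR}.
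\end{remark}

\subsection{Outline}

Section~\ref{sec:prelim} collects facts on parabolic functors and Bruhat cells. In Section~\ref{sec:def} we compare three definitions of character sheaves and describe the cuspidal ones. Section~\ref{sec:series} treats induction series and completes the proof of Theorem~\ref{thm:A}. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:char} and~\ref{sec:Frobenius}, which are independent of each other. We end with two examples.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Monodromic complexes}

All complexes are bounded constructible complexes of \'etale $\bk$-sheaves, and we ignore Tate twists. If $p=0$, the condition ``prime to $p$'' is empty. For a group $H$ acting on a variety $X$, we write $D_H(X)$ for the equivariant derived category and $\Perv_H(X)$ for its perverse heart, normalized so that forgetting the equivariance is t-exact. The \emph{composition factors} of a complex are those of its perverse cohomology objects.

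A \emph{Kummer sheaf} on a torus $Z$ is a rank-$1$ local system of order prime to $p$. If $Z$ acts on $X$, a complex on $X$ is \emph{$Z$-monodromic} if each of its composition factors $A$ satisfies $\mathrm{act}^*A\cong\cK\boxtimes A$ for some Kummer sheaf $\cK$. We use the following standard facts.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} Monodromic complexes form a triangulated category, which is the direct sum of the subcategories attached to the various $\cK$. They are preserved by Verdier duality, and by $f^*$ and $f_!$ for $Z$-equivariant maps $f$.
\item\label{M2} A complex on $Z$ itself is monodromic if and only if its cohomology sheaves are local systems whose monodromy groups have order prime to $p$. Hence, if $f$ is a translate of a homomorphism of tori, $f^*$ preserves monodromic complexes. If $f$ is surjective and $f^*K$ is monodromic, then so is $K$.
\end{enumerate}

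\subsection{Induction and restriction functors}

The group $G$ acts on itself by conjugation. We write $g_{\mathrm s}$ for the semisimple part of $g$, and $\cU_G$ for the unipotent variety. Each fiber of $G\to G\git G$ is a finite union of conjugacy classes.

Let $P=L\ltimes U_P$ be a parabolic subgroup, $P^-$ its opposite with respect to $L$, and $i:P\to G$, $q:P\to L$ the natural maps. We set
\[
\res_P=q_!i^*,\qquad \pres_P=q_*i^!\ :\ D_G(G)\to D_L(L).
\]
For $K\in D_L(L)$, let $\ind_P(K)$ be the pushforward along $G\times^PP\to G$ of the complex induced by $q^*K[2\dim U_P]$. As in~\cite[\S 2.1]{AHJR1}, these functors are transitive, and $\res_P$ and $\pres_P$ are respectively left and right adjoint to $\ind_P$. We will use the open subset
\[
L_\reg=\{l\in L\mid \rZ_G(l_{\mathrm s})^\circ\subseteq L\}.
\]

\begin{lemma}
\label{lem:stalk}
Let $A\in D_G(G)$.
\begin{enumerate}
\item The stalk of $\res_P(A)$ at $l\in L$ is a shift of $R\Gamma_c(l\cdot\rZ_{U_P}(l_{\mathrm s}),A)$.
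\item We have $\res_P(A)|_{L_\reg}\cong A|_{L_\reg}[-2\dim U_P]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U'=\rZ_{U_P}(l_{\mathrm s})$, a connected group. Conjugation induces isomorphisms $U_P\times^{U'}lU'\to lU_P$ and $U_P\times L_\reg\to L_\reg U_P$. Both claims follow by equivariance of $A$.
\end{proof}

For $\Qbar_\ell$-coefficients, the next result is due to Bezrukavnikov--Yom Din~\cite{BY}.

\begin{proposition}
\label{prop:exact}
The functors $\res_P$, $\pres_P$ and $\ind_P$ are t-exact, and $\res_P\cong\pres_{P^-}$ on $\Perv_G(G)$.
\end{proposition}

\begin{proof}
We first show that $\res_P$ is right t-exact. It suffices to consider $A=j_!\cE[\dim S]$, where $\cE$ is a local system on an irreducible locally closed invariant subset $j:S\to G$ whose conjugacy classes all have the same dimension $d$. Then $\dim S=d+e$, where $e$ is the dimension of the image of $S$ in $G\git G$. Let $l$ belong to a class $c$ of $L$. By~\cite[Proposition~1.2(a)]{L84} we have $\dim(S\cap lU_P)\leq\frac12(d-\dim c)$. So if $\mathcal H^n(\res_PA)_l\neq0$, then $\dim c\leq -n-e$, and $l$ lies over the image of $S$. Since $L\git L\to G\git G$ is finite, such elements $l$ form a set of dimension at most $-n$, as required.

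By duality, $\pres_P$ is left t-exact. Braden's theorem~\cite{Br,Ri}, applied to conjugation by a generic cocharacter of $\rZ(L)^\circ$, identifies the complexes underlying $\res_P(A)$ and $\pres_{P^-}(A)$. So both functors are t-exact. For perverse $A$ the isomorphism is automatically equivariant, since $L$ is connected. Finally, $\ind_P$ is t-exact because both of its adjoints are.
\end{proof}

We say that $A\in\Perv_G(G)$ is \emph{cuspidal} if $\res_P(A)=0$ for all $P\neq G$. By Proposition~\ref{prop:exact} one can use $\pres_P$ instead, and subquotients of cuspidal objects are cuspidal.

\subsection{Products of Bruhat cells}
\label{ss:Bruhat}

Fix a pinning of $G$, with Borel subgroup $B=TU$ and Weyl group $W$. Let $|w|$ be the length of $w\in W$ and $\dot w$ its Tits representative. Set $G_w=B\dot wB$, and define $\tau_w:G_w\to T$ by $\tau_w(u\dot wtu')=t$. The multiplication of cells is described as follows, compatibly with the maps $\tau$.
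\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} If $|vw|=|v|+|w|$, then $G_v\times G_w$ is a $U$-torsor over $G_{vw}\times_TT^2$. Here $T^2\to T$ is the map $(t_1,t_2)\mapsto w^{-1}(t_1)t_2$.
\item\label{B2} Let $s$ be a simple reflection, with root $\alpha$. Then $G_s\times G_s$ is the union of a closed part, which is an iterated affine bundle over $G_1\times_TT^2$, and an open part, which is a $U$-torsor over $G_s\times_T(T^2\times\Gm)$. The maps to $T$ are $(t_1,t_2)\mapsto\alpha^\vee(-1)s(t_1)t_2$ and $(t_1,t_2,x)\mapsto\alpha^\vee(x)s(t_1)t_2$.
\end{enumerate}
To check~\ref{B2}, note that the pairs $(u_\alpha(y)\dot st_1,\ u_\alpha(z)\dot st_2u)$, with $y,z\in\mathbb A^1$ and $u\in U$, parametrize $G_s\times^UG_s$. The closed part is given by $z=0$. On the open part one uses that $\dot su_\alpha(z)\dot s\in U_\alpha\dot s\alpha^\vee(-z)U_\alpha$ for $z\neq0$. All these descriptions are defined over $\bZ$.

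Let $\Delta_{w,\cK}$ be the extension by zero of $\tau_w^*\cK$ to $G$, for a Kummer sheaf $\cK$ on $T$. Let $\delta_w$ and $\delta_w^-$ be the constant sheaves on $U\dot wU$ and $U\dot w^{-1}U$, extended by zero. We write $*$ for convolution with compact supports. For a $W$-orbit $\theta$ of Kummer sheaves, let $\langle\theta\rangle$ be the triangulated category generated by the $\Delta_{w,\cK}$ with $w\in W$ and $\cK\in\theta$.

\begin{lemma}
\label{lem:conv}
The category $\langle\theta\rangle$ is stable under $\cF\mapsto\delta_w*\cF*\delta_w^-$.
\end{lemma}

\begin{proof}
This category is stable under translation by elements of $T$. By~\ref{B1} it is therefore enough to consider convolution with $\delta_s$ on either side. If $|sv|>|v|$, then $\delta_s*\Delta_{v,\cK}$ is a shift of $\Delta_{sv,\cK}$ by~\ref{B1}. Otherwise it is a shift of $\delta_s*\delta_s*\Delta_{sv,\cK}$. By~\ref{B2}, this is an extension of shifts of $\Delta_{sv,\cK}$ and $\Delta_{v,\cK}\otimes R\Gamma_c(\Gm,\beta^*\cK)$, for some cocharacter $\beta$ of $T$. Convolution on the right is treated in the same way, and replaces $\cK$ by a $W$-conjugate.
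\end{proof}

\section{Definitions}
\label{sec:def}

\subsection{The horocycle transform}

Let $B$ act by conjugation on $G$ and on $G/U$, and consider the maps of quotient stacks
\[
[G/G]\xleftarrow{\ a\ }[G/B]\xrightarrow{\ b\ }[(G/U)/B].
\]
The map $a$ is proper and $b$ is smooth. We set $\hc=b_!a^*$, and denote by $\ch=a_*b^!$ its right adjoint. We view complexes on $G/U$ as complexes on $G$ by pullback.

The torus $T$ acts on $G/U$ by right translation. Let $\cM\subset D_B(G/U)$ be the category of $T$-monodromic complexes. It is generated by the $\Delta_{w,\cK}$ with $w^*\cK\cong\cK$, and by~\ref{M1} it is the direct sum of the subcategories $\cM_\theta$ attached to the $W$-orbits of Kummer sheaves. The complexes
\[
K_w^{\cK}=\ch(\Delta_{w,\cK})
\]
are, up to shift, those defined in~\cite[\S 2]{L85}. For a set $\Theta$ of orbits we put $\cM_\Theta=\bigoplus_{\theta\in\Theta}\cM_\theta$, and denote by $\cC_\Theta$ the triangulated category generated by $\ch(\cM_\Theta)$.

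\begin{lemma}
\label{lem:hcch}
The functor $\hc\circ\ch$ preserves each $\cM_\theta$.
\end{lemma}

\begin{proof}
By base change, $\hc\,\ch(\cF)$ is a shift of the complex obtained by pulling back $\cF$ along $(g,u,x)\mapsto x^{-1}gux$ and integrating over $u\in U$ and $xB\in G/B$. Stratify $G/B$ by Bruhat cells. The complex $\cF$ is equivariant for left and right translation by $U$. So the substitution $x'=ux$ identifies the contribution of the cell of $w$ with a shift of $\delta_w*\cF*\delta_w^-$. We conclude by Lemma~\ref{lem:conv}.
\end{proof}

With $\Qbar_\ell$-coefficients, $A$ is a direct summand of $\ch\,\hc(A)$. The following statement will replace this fact.

\begin{lemma}
\label{lem:approx}
Let $A\in D_G(G)$ belong to $\pD^{\geq m}$.
\begin{enumerate}
\item The perverse sheaf $\pH^m(A)$ embeds in $\pH^m(\ch\,\hc(A))$.
\item If $\hc(A)\in\cM_\Theta$, then for any $n$ there is a morphism $A\to A_n$, with $A_n\in\cC_\Theta$, whose cone belongs to $\pD^{\geq n}$.
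\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the Springer sheaf, a perverse sheaf supported on $\cU_G$. By base change $\ch\,\hc(A)\cong A*\mathcal S$. The fundamental class of the Springer fiber $G/B$ over $1$ is a nonzero morphism from the skyscraper sheaf at $1$ to $\mathcal S$. It is injective; let $\mathcal Q$ be its cokernel. We obtain a distinguished triangle
\[
A\to\ch\,\hc(A)\to A*\mathcal Q\xrightarrow{+1}.
\]
The multiplication of $G$ is affine, so $A*\mathcal Q\in\pD^{\geq m}$ by Artin's theorem. This proves~(1).

For~(2), set $A^{(j)}=A*\mathcal Q^{*j}\in\pD^{\geq m}$. By the triangle and Lemma~\ref{lem:hcch}, $\hc(A^{(j)})\in\cM_\Theta$ for all $j$. Composing the connecting morphisms gives $A^{(j)}[-j]\to A$, whose cone is an iterated extension of shifts of the $\ch\,\hc(A^{(i)})$ with $i<j$. We take for $A_n$ this cone, with $j$ large.
\end{proof}

\subsection{Character sheaves}

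\begin{theorem}
\label{thm:def}
For $A\in D_G(G)$ the following conditions are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\hc(A)$ is $T$-monodromic;
\item $\res_P(A)$ is $\rZ(L)^\circ$-monodromic for every parabolic subgroup $P=L\ltimes U_P$, including $P=G$;
\item every composition factor of $A$ is a composition factor of some $K_w^{\cK}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). We may assume that $P\supseteq B$ and $L\supseteq T$. Set $K=\res_P(A)$, and let $\hc_L,\ch_L$ be the functors for $L$. Then
\begin{equation}
\label{eqn:hcres}
\hc_L(K)\cong\hc(A)|_{P/U},
\end{equation}
so $\hc_L(K)$ and $\ch_L\hc_L(K)$ are $\rZ(L)^\circ$-monodromic. By Lemma~\ref{lem:approx}(1), so is the lowest perverse cohomology object of $K$. Removing it and repeating the argument, we see that $K$ is $\rZ(L)^\circ$-monodromic.

(b)$\Rightarrow$(a). For a sequence $\mathbf w=(w_1,\dots,w_r)$ in $W$, pull back $A$ to $G_{w_1}\times\dots\times G_{w_r}$ by multiplication, and let $I_{\mathbf w}$ be the $!$-pushforward of the result to $T^r$. Call $\mathbf w$ \emph{good} if $I_{\mathbf w}$ is monodromic. By $U$-equivariance, $\hc(A)|_{G_w}$ is a shift of $\tau_w^*I_{(w)}$. So we must show that each $(w)$ is good. We have three rules.
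\begin{itemize}
\item Goodness is invariant under cyclic permutations, because $A$ is equivariant for conjugation.
\item If $|w_1w_2|=|w_1|+|w_2|$, then $(w_1,w_2,\dots)$ is good if and only if $(w_1w_2,\dots)$ is. Indeed, by~\ref{B1} one complex is a shift of the pullback of the other under a surjective homomorphism, and~\ref{M2} applies.
\item If $(1,\dots)$ and $(s,\dots)$ are good, then so is $(s,s,\dots)$. Indeed, by~\ref{B2} the complex $I_{(s,s,\dots)}$ is an extension of shifts of a pullback of $I_{(1,\dots)}$ and of the integral over $\Gm$ of a pullback of $I_{(s,\dots)}$.
\end{itemize}
We now argue by induction on $|w|$. If $|sws|=|w|$ and $sws\neq w$, then $\{w,sws\}=\{sw',w's\}$ for some $w'$ of length $|w|-1$. The first two rules show that $(w)$ is good if and only if $(sws)$ is. If $w=sw's$ with $|w'|=|w|-2$, the three rules show that $(w)$ is good, since $(w')$ and $(sw')$ are.

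By~\cite[Theorem~3.2.9]{GP}, any $w$ can be brought to an element of minimal length in its conjugacy class by conjugations by simple reflections which do not increase the length. So we may assume that $w$ has minimal length. Let $P=L\ltimes U_P$ be the smallest standard parabolic subgroup containing $G_w$. By~\cite[\S 3.1]{GP}, $w$ has no eigenvalue $1$ on the span of the coroots of $L$. Therefore the homomorphism
\[
T\times\rZ(L)^\circ\to T,\qquad(t,z)\mapsto w^{-1}(t)t^{-1}z
\]
is surjective. Since $G_w$ is a union of cosets of $U_P$, the complex $I_{(w)}$ is the same for $A$ and for $\res_P(A)$. It is thus $\rZ(L)^\circ$-monodromic. It is also equivariant for the action of $t\in T$ by translation by $w^{-1}(t)t^{-1}$. By~\ref{M2} it is monodromic.

By t-exactness of $\res_P$, condition~(b) holds for a complex if and only if it holds for its composition factors. The same is then true of~(a). Now (c)$\Rightarrow$(a) follows from Lemma~\ref{lem:hcch}, and (a)$\Rightarrow$(c) follows from Lemma~\ref{lem:approx}(1) applied to each composition factor.
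\end{proof}

\begin{definition}
We denote by $D_\ch(G)$ the category of complexes which satisfy the conditions of Theorem~\ref{thm:def}. Its perverse objects are called \emph{character sheaves}. For a $W$-orbit $\theta$, we denote by $D_\theta(G)$ the subcategory of the objects $A$ with $\hc(A)\in\cM_\theta$, and say that they have \emph{central character} $\theta$.
\end{definition}

Character sheaves form a Serre subcategory of $\Perv_G(G)$.

\begin{proposition}
\label{prop:central}
We have $D_\ch(G)=\bigoplus_\theta D_\theta(G)$, and $D_\theta(G)$ consists of the complexes whose composition factors occur in objects of $\cC_{\{\theta\}}$. The functors $\ind_P$ and $\res_P$ preserve character sheaves, compatibly with central characters.
\end{proposition}

\begin{proof}
Let $A\in D_\theta(G)$ and $A'\in D_{\theta'}(G)$ with $\theta\neq\theta'$, and choose $A'\to A'_n$ as in Lemma~\ref{lem:approx}, with $A'_n\in\cC_{\{\theta'\}}$. For large $n$ we have $\Hom(A,A')=\Hom(A,A'_n)$, which vanishes by adjunction.

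Now let $A\in D_\ch(G)$ belong to $\pD^{\leq m}$. By this orthogonality and Lemma~\ref{lem:hcch}, $A_n=\bigoplus_\theta A_{n,\theta}$ with $A_{n,\theta}\in D_\theta(G)$. For large $n$, $A$ is the direct sum of the truncations $A_\theta={}^{\mathrm p}\tau_{\leq m}A_{n,\theta}$, and $A_{n,\theta}$ has no perverse cohomology in the degrees strictly between $m$ and $n$. Since $\hc$ has finite perverse amplitude, $\hc(A_\theta)$ is then a truncation of $\hc(A_{n,\theta})$. So $A_\theta\in D_\theta(G)$, which proves the decomposition.

It follows that each $D_\theta(G)$ contains the composition factors of its objects. Together with Lemma~\ref{lem:approx}(1), this gives the stated description. The claim on $\res_P$ follows from~\eqref{eqn:hcres}. For $w$ in the Weyl group of a standard Levi subgroup $L$, base change shows that $\ind_P$ sends the complex $K_w^{\cK}$ for $L$ to a shift of $K_w^{\cK}$ for $G$. The claim on $\ind_P$ follows by t-exactness.
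\end{proof}

\subsection{Cuspidal character sheaves}
\label{ss:cusp}

An element $g\in G$ is \emph{isolated} if $\rZ_G(g_{\mathrm s})^\circ$ lies in no proper Levi subgroup, or equivalently if its connected center is $\rZ(G)^\circ$. The isolated elements form finitely many orbits under conjugation and translation by $\rZ(G)^\circ$, see~\cite[\S 2.7]{L84}.

For a semisimple element $s$, the set of $g$ such that $g_{\mathrm s}$ is conjugate to $s$ identifies with $G\times^{H}s\,\cU_{H^\circ}$, where $H=\rZ_G(s)$. So the objects $A\in\Perv_G(G)$ supported on this set correspond to the objects $\xi\in\Perv_H(\cU_{H^\circ})$. We call $\xi$ cuspidal if it is cuspidal for $H^\circ$. Over $\bC$, this agrees with~\cite[\S 3.4]{PR} via the exponential map.

\begin{proposition}
\label{prop:cusp}
\begin{enumerate}
\item A cuspidal object of $\Perv_G(G)$ is supported on isolated elements. It is a character sheaf if and only if it is $\rZ(G)^\circ$-monodromic.
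\item For $s$, $A$, $\xi$ as above and $A\neq0$, the sheaf $A$ is cuspidal if and only if $s$ is isolated and $\xi$ is cuspidal.
\end{enumerate}
\end{proposition}

\begin{proof}
An element which is not isolated belongs to $L_\reg$ for some $L\neq G$. So~(1) follows from Lemma~\ref{lem:stalk}(2) and Theorem~\ref{thm:def}(b).

For~(2), we may assume that $s$ is isolated. If $P\neq G$ has a Levi factor $L$ containing $s$, then $P\cap H^\circ$ is a proper parabolic subgroup of $H^\circ$, and all proper parabolic subgroups of $H^\circ$ arise in this way. By Lemma~\ref{lem:stalk}(1), the stalk of $\res_P(A)$ at $su$, for $u\in L\cap H^\circ$ unipotent, is a shift of the stalk of $\res_{P\cap H^\circ}(\xi)$ at $u$. Up to conjugation, these are all the stalks which can be nonzero.
\end{proof}

This proves Theorem~\ref{thm:A}(3). It also shows that a simple cuspidal character sheaf has the form $\IC(\Sigma,\cE)$, where $\Sigma$ is a single $G\times\rZ(G)^\circ$-orbit of isolated elements.

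\section{Partition into induction series}
\label{sec:series}

In this section $H$ is an algebraic group with $H^\circ=G$. We consider two settings at the same time:
\begin{enumerate}[label=(\Roman*)]
\item the objects of $\Perv_H(G)$ whose underlying sheaf is a character sheaf;
\item the objects of $\Perv_H(G)$ supported on $\cU_G$.
\end{enumerate}
A \emph{cuspidal datum} is a pair $(L,C)$, where $L$ is a Levi subgroup of $G$ and $C\in\Perv_L(L)$ is simple and cuspidal. We require $C$ to be a character sheaf in case~(I), and to be supported on $\cU_L$ in case~(II). We set $N=\rN_H(L)$.

For a subgroup $H'$ of finite index in a group $H''$, we denote by $\gamma_{H'}^{H''}$ the left and right adjoint of the forgetful functor on equivariant sheaves, as in~\cite[\S 3.2]{PR}. We omit forgetful functors from the notation, and put
\[
I(L,C)=\gamma_G^H\,\ind_P(C)
\]
for a parabolic subgroup $P$ with Levi factor $L$.

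\subsection{Sheaves induced from a cuspidal datum}

\begin{proposition}
\label{prop:induced}
Let $(L,C)$ be a cuspidal datum, and $I=I(L,C)$.
\begin{enumerate}
\item Up to canonical isomorphism, $I$ does not depend on $P$.
\item Let $Q\subseteq G$ be a parabolic subgroup with Levi factor $M$. If $M$ contains no $H$-conjugate of $L$, then $\res_Q(I)=0$. If $M=L$, then $\res_Q(I)\cong\bigoplus_{w\in N/L}{}^wC$.
\item There is a canonical algebra isomorphism $\End(I)\cong\End(\gamma_L^NC)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Case \textup{(I)}, with $H=G$.} Write $C=\IC(\Sigma,\cE)$ and $\Sigma_\reg=\Sigma\cap L_\reg$, and let $Y$ be the union of the conjugates of $\Sigma_\reg$. We use the following geometric facts from~\cite[\S\S 3--4]{L84}. The proper map $\phi:G\times^P\overline\Sigma U_P\to G$ has image $\overline Y$, and $Y$ is smooth and open in $\overline Y$. Over $Y$, the map $\phi$ identifies with $\pi:G\times^L\Sigma_\reg\to Y$, which is a Galois covering with group $\rN_G(L,\Sigma)/L$. Hence $I|_Y$ is a shift of $\pi_*\widetilde\cE$, where $\widetilde\cE$ is the local system induced by $\cE$.

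If $A$ is a simple subobject of $I$, then $C$ is a quotient of $\res_P(A)$. By Lemma~\ref{lem:stalk}(2), $A$ is nonzero on $\Sigma_\reg$, hence on $Y$. The same holds for simple quotients, using $\pres_P\cong\res_{P^-}$. Therefore
\[
I\cong\IC(Y,\pi_*\widetilde\cE),
\]
which proves~(1). The isomorphism of stacks $[Y/G]\cong[\Sigma_\reg/\rN_G(L,\Sigma)]$ identifies $I|_Y$ with a shift of the restriction of $\gamma_L^NC$. Since intermediate extension is fully faithful, (3) follows.

We turn to~(2). The composition factors of $\res_Q(I)$ are $\rZ(M)^\circ$-monodromic, so their supports all meet $M_\reg$. Thus $\res_Q(I)$ is the intermediate extension of its restriction to $M_\reg$, which is a shift of $I|_{M_\reg}$.

Let $m\in M_\reg$, and let $xP$ be a point of $\phi^{-1}(m)$. Multiplying $x$ by an element of $U_P$, we may assume that $s=x^{-1}m_{\mathrm s}x$ lies in $L$. It is then isolated in $L$. We have $\rZ_L(s)^\circ\subseteq x^{-1}Mx$, so the connected center of $x^{-1}Mx$ is contained in that of $\rZ_L(s)^\circ$, which is $\rZ(L)^\circ$. Hence $L\subseteq x^{-1}Mx$. This proves the vanishing statement. If $M=L$, it shows that $x\in N$. So $\phi^{-1}(L_\reg)$ is the disjoint union of the ${}^w\overline\Sigma\cap L_\reg$ for $w\in N/L$, and the formula for $\res_Q(I)$ follows by base change.

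\emph{Case \textup{(I)} in general.} As a $G$-equivariant sheaf, $I$ is the direct sum of the conjugates of $\ind_P(C)$ under $H/G$. This gives~(1) and~(2). The proof of~(3) is the same, using $[H\cdot Y/H]\cong[\Sigma_\reg/\rN_H(L,\Sigma)]$.

\emph{Case \textup{(II)}.} Set $Z=\rZ(L)^\circ$, and $\widehat C=\underline\bk_Z[\dim Z]\boxtimes C$ on $Z\times\cU_L\cong Z\,\cU_L$. This is a simple cuspidal character sheaf by Proposition~\ref{prop:cusp}. Let $\widehat I=I(L,\widehat C)$. By base change, restriction to unipotent varieties commutes with $\ind$, with $\res$ and with their adjunction. After a shift by $-\dim Z$ it sends $\widehat C$ to $C$ and $\widehat I$ to $I$. This gives~(1) and~(2). It also identifies the algebra morphism $\End(\widehat I)\to\End(I)$ with the restriction map
\[
\Hom(\res_P\widehat I,\widehat C)\to\Hom(\res_PI,C).
\]
By~(2), this is the direct sum of the maps $\Hom({}^w\widehat C,\widehat C)\to\Hom({}^wC,C)$, each of which is bijective. For the same reason $\End(\gamma_L^N\widehat C)\cong\End(\gamma_L^NC)$, and~(3) follows.
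\end{proof}

\subsection{Parametrization}

The \emph{induction series}, or simply the series, of $(L,C)$ is the set of isomorphism classes of simple quotients of $I(L,C)$. Let $\fC_L$ be the set of isomorphism classes of simple objects of $\Perv_N(L)$ whose underlying $L$-equivariant sheaf is cuspidal and of the kind considered in~(I), resp.~(II).

\begin{theorem}
\label{thm:series}
In each of the settings \textup{(I)} and \textup{(II)} the following holds.
\begin{enumerate}
\item The simple subobjects and the simple quotients of $I(L,C)$ are the same. The series of the $H$-conjugacy classes of cuspidal data form a partition of the set of simple objects.
\item The series of $(L,C)$ is in canonical bijection with the set of simple modules over $\End(\gamma_L^NC)$, which is a twisted group algebra of the stabilizer of $C$ in $N/L$.
\item The set of simple objects is in canonical bijection with $\bigsqcup_L\fC_L$, where $L$ runs over the $H$-conjugacy classes of Levi subgroups of $G$.
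\end{enumerate}
\end{theorem}

\begin{proof}
Let $I=I(L,C)$, and let $\mathcal B$ be the abelian category of subquotients of finite direct sums of copies of $I$. By Propositions~\ref{prop:exact} and~\ref{prop:induced}(2), the functors $\res_P$ and $\pres_P$ are exact and send $\mathcal B$ to semisimple objects.

(1) A simple $A\in\mathcal B$ is a subobject of $I$ if and only if $C$ occurs in $\res_P(A)\cong\pres_{P^-}(A)$. This holds if and only if $A$ is a quotient of $\gamma_G^H\ind_{P^-}(C)\cong I$.

Given any simple object $A$, choose $P$ minimal such that $\pres_P(A)\neq0$, and a simple subobject $C$ of $\pres_P(A)$. Then $C$ is cuspidal by exactness and transitivity, and $A$ is in the series of $(L,C)$. If $A$ is also in the series of $(L',C')$, then $\pres_PI(L',C')\neq0$, so $L$ contains a conjugate of $L'$. By symmetry we may assume that $L=L'$. Then $C$ occurs in $\bigoplus_w{}^wC'$, so the two data are conjugate.

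(2) The functor $\Hom(I,-)\cong\Hom(C,\pres_P(-))$ is exact on $\mathcal B$, so $I$ is projective in $\mathcal B$. Hence this functor induces a bijection between the simple quotients of $I$ and the simple right $\End(I)$-modules. We conclude by Proposition~\ref{prop:induced}(3), since $\End(\gamma_L^NC)=\bigoplus_{w\in N/L}\Hom({}^wC,C)$; compare~\cite[\S 2.2]{PR}.

(3) By Clifford's theorem, the sheaf underlying an element of $\fC_L$ is a direct sum of $N$-conjugates of a single $C$. The $N$-equivariant sheaves with this property form an abelian category with projective generator $\gamma_L^NC$. So its simple objects also correspond to the simple $\End(\gamma_L^NC)$-modules.
\end{proof}

Case~(I) with $H=G$ completes the proof of Theorem~\ref{thm:A}. By construction, the bijections above are compatible with bijective homomorphisms of algebraic groups, in particular with Frobenius morphisms.

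\begin{remark}
Case~(II) is a modular generalized Springer correspondence for the possibly disconnected group $H$, in any characteristic. Over $\bC$, such a statement is proved in~\cite{PR} by Fourier transform, for the class of parabolic subgroups of the neutral component mentioned in~\cite[Remark~3.1]{PR}.
\end{remark}

\section{Independence of the characteristic}
\label{sec:char}

Fix a prime $p\neq\ell$. Let $V$ be the valuation ring of $\Qbar_p\cong\bC$, and let $G$ be a split reductive group scheme over $V$. We indicate the generic and special fibers by the subscripts $\eta$ and $\sigma$. The nearby cycles functor $\Psi$ is t-exact~\cite[\S 4]{Il}. It commutes with proper pushforward and smooth pullback, hence extends to equivariant derived categories.

We will use universally locally acyclic (ULA) complexes over $V$. If $K$ and $K'$ are ULA, then $\Psi(K_\eta)\cong K_\sigma$ and $\Hom(K,K')\cong\Hom(K_\eta,K'_\eta)$, and the map induced by $\Psi$ on this space is restriction to the special fiber; see~\cite[Theorem~4.1]{HS}.

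Kummer sheaves of order prime to $p$ extend to $T$ over $V$, and are the same on both fibers. Let $\Theta$ be the set of their $W$-orbits, and set $D'_\ch(G_\eta)=\bigoplus_{\theta\in\Theta}D_\theta(G_\eta)$. The following is the precise form of Theorem~\ref{thm:B}.

\begin{theorem}
\label{thm:Psi}
The functor $\Psi$ restricts to a t-exact equivalence $D'_\ch(G_\eta)\to D_\ch(G_\sigma)$. It preserves central characters and commutes with $\ind_P$, $\res_P$ and $\pres_P$.
\end{theorem}

\begin{proof}
\emph{Step 1: $\Psi$ is an equivalence $\cM_{\Theta,\eta}\to\cM_{\Theta,\sigma}$.} Let $\nabla_{w,\cK}$ be the $*$-extension of $\tau_w^*\cK$. A Bott--Samelson resolution realizes $G_w$ as the complement of a relative normal crossing divisor in a smooth $V$-scheme which is proper over $G$. Since $\cK$ has order prime to $p$, it is tamely ramified along this divisor. Hence $\Delta_{w,\cK}$ and $\nabla_{w,\cK}$ are ULA, and their formation commutes with passage to the fibers~\cite[Exp.~XIII, \S 2.1]{SGA7}.

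On either fiber, each of these two families (with $w^*\cK\cong\cK$) generates $\cM_\Theta$. The space $\Hom^\bullet(\Delta_{w,\cK},\nabla_{w',\cK'})$ vanishes if $w\neq w'$. For $w=w'$ it is the $B$-equivariant cohomology of $G_w/U$ with coefficients in $\tau_w^*(\cK^{-1}\otimes\cK')$. This is computed from the cohomology of the schemes $B^n\times G_w/U$, which are products of affine spaces and split tori, with coefficients in Kummer sheaves of order prime to $p$. So it is invariant under specialization, and the claim follows.

\emph{Step 2: $\Psi$ is an equivalence $\cC_{\Theta,\eta}\to\cC_{\Theta,\sigma}$.} Let $\cF$ and $\cF'$ be of the form $\Delta_{w,\cK}$ over $V$. The functors $\hc$ and $\ch$, and their adjunction, commute with passage to the fibers. The complexes $\ch(\cF)$ and $\ch(\cF')$ are ULA, since $a$ is proper and $b$ is smooth. So it suffices to show that restriction to the special fiber is bijective on
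\[
\Hom^\bullet(\ch\,\cF,\ch\,\cF')=\Hom^\bullet(\hc\,\ch\,\cF,\cF').
\]
The proofs of Lemmas~\ref{lem:conv} and~\ref{lem:hcch} are valid over $V$. They show that the complex underlying $\hc\,\ch(\cF)$ is an iterated extension of shifts of objects $\Delta_{v,\cK''}$ with $\cK''$ of order prime to $p$. In particular it is ULA, and its generic fiber lies in $\cM_{\Theta,\eta}$. The bijectivity now follows from Step~1.

\emph{Step 3.} By Lemma~\ref{lem:approx}(2), each object of $D'_\ch(G_\eta)$, resp.~$D_\ch(G_\sigma)$, is a perverse truncation of an object of $\cC_{\Theta,\eta}$, resp.~$\cC_{\Theta,\sigma}$. Conversely, such truncations belong to these categories by Proposition~\ref{prop:central}. Since $\Psi$ is t-exact, Step~2 shows that it restricts to an essentially surjective functor $D'_\ch(G_\eta)\to D_\ch(G_\sigma)$, which preserves central characters.

Let $A,A'\in D'_\ch(G_\eta)$. The categories $\cC_{\Theta,\eta}$ and $D'_\ch(G_\eta)$ are stable under Verdier duality. So Lemma~\ref{lem:approx}(2) and its dual provide morphisms $X\to A$ and $A'\to X'$, with $X,X'\in\cC_{\Theta,\eta}$, whose cones lie in $\pD^{\leq-m}$ and $\pD^{\geq n}$ respectively. Choose first $m$, and then $n$, large enough. Then
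\[
\Hom(A,A')\cong\Hom(X,A')\cong\Hom(X,X').
\]
By t-exactness the same holds after applying $\Psi$. Hence $\Psi$ is fully faithful by Step~2.

Finally, $\Psi$ commutes with $\ind_P$, which is a smooth pullback followed by a proper pushforward. The adjoints of $\ind_P$ preserve the categories considered: for $\res_P$ this is Proposition~\ref{prop:central}, and for $\pres_P$ it follows by duality. Being an equivalence, $\Psi$ commutes with these adjoints too.
\end{proof}

\begin{corollary}
\label{cor:badchar}
Assume that $G$ is semisimple. Then $\Psi$ induces a bijection between:
\begin{itemize}
\item the conjugacy classes of pairs $(s,\xi)$ for $G_{\bC}$, as in Theorem~\ref{thm:A}\textup{(3)}, such that the order of $s$ is a power of $p$ and the central character has order prime to $p$;
\item the simple cuspidal perverse sheaves on the unipotent variety of $G_{\Fbar_p}$.
\end{itemize}
\end{corollary}

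\begin{proof}
By Theorem~\ref{thm:Psi}, $\Psi$ induces a bijection on simple cuspidal objects. An isolated semisimple element $s$ has finite order, so we may assume that it belongs to $T(V)$. The sheaf attached to $(s,\xi)$ is supported over the image of $s$ in $T\git W$, so its nearby cycles are supported over the image of the reduction of $s$. This reduction is trivial if and only if the order of $s$ is a power of $p$.
\end{proof}

\section{Frobenius-stable character sheaves}
\label{sec:Frobenius}

We now assume that $\bK=\Fbar_p$, and fix a Frobenius morphism $F$. An element of a group is \emph{$\ell$-regular} if its order is prime to $\ell$. For a finite abelian group $X$ we write $X_\ell$ for its Sylow $\ell$-subgroup, and we write $n_\ell$ and $n_{\ell'}$ for the $\ell$-part and the prime-to-$\ell$ part of an integer $n$.

Call \emph{orbital} a simple object of $\Perv_G(G)$ supported on the closure of one conjugacy class. We will compare three numbers:
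\begin{itemize}
\item $n^\ch(G)$, the number of $F$-stable simple character sheaves;
\item $n^\orb(G)$, the number of $F$-stable orbital sheaves;
\item $n^\reg(G)$, the number of $\ell$-regular conjugacy classes of $G^F$.
\end{itemize}
By Brauer's theorem, Theorem~\ref{thm:C} states that $n^\ch(G)=n^\reg(G)$.

\subsection{Sums over Levi subgroups}

For a Levi subgroup $M$ we write $Z_M=\rZ(M)^\circ$ and $W_G(M)=\rN_G(M)/M$. For a function $f$ of the pairs $(M,F)$, we set
\[
\langle f\rangle_G=\sum_M\frac{|M^F|}{|G^F|}\,f(M,F),
\]
where $M$ runs over \emph{all} the $F$-stable Levi subgroups of $G$. We usually omit $F$. By Lang's theorem, the conjugates of a given $F$-stable $M$ contribute
\begin{equation}
\label{eqn:Lang}
\frac1{|W_G(M)|}\sum_{w\in W_G(M)}f(M,wF)
\end{equation}
to this sum. If $f$ is defined on all connected reductive groups with a Frobenius morphism, then it is determined by the numbers $\langle f\rangle_G$, by induction on $\dim G$.

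\subsection{Commuting pairs}

A \emph{pair} in $G$ is a couple $(g,D)$, where $g\in G$ and $D$ is a connected component of $\rZ_G(g)$. Let $g\in G^F$. The classes of $G^F$ contained in the class of $g$ are as numerous as the $F$-stable conjugacy classes of $\pi_0\rZ_G(g)$. The $F$-stable simple $\bk$-representations of $\pi_0\rZ_G(g)$ are as numerous as its $F$-stable $\ell$-regular classes. Therefore:
\begin{itemize}
\item $n^\reg(G)$ counts the $F$-stable conjugacy classes of pairs with $g$ $\ell$-regular;
\item $n^\orb(G)$ counts the $F$-stable conjugacy classes of pairs with $D$ $\ell$-regular.
\end{itemize}

Say that a torus of $\rZ_G(g)$ is \emph{attached} to $(g,D)$ if it is centralized by an element of $D$. The pair is \emph{elliptic} if $Z_G$ is a maximal attached torus.

\begin{lemma}
\label{lem:pairs}
Let $(g,D)$ be a pair, and $E=\rZ_G(g)$.
\begin{enumerate}
\item The maximal attached tori are conjugate under $E^\circ$. If $a\in D$ normalizes a Borel subgroup $B_1$ of $E^\circ$, their dimension is that of the fixed points of $a$ in the maximal torus quotient of $B_1$.
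\item The conjugacy classes of pairs in $G$ correspond bijectively to those of the couples formed by a Levi subgroup $M$ and an elliptic pair in $M$. This bijection preserves the orders of $g$ and $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S$ be a torus centralized by $a\in D$. Multiplying $a$ by an element of the connected group $\rZ_{E^\circ}(S)$, we may assume that it normalizes a Borel pair of this group. Using a generic cocharacter of $S$, we extend the latter to a Borel pair $(B_1,T_1)$ of $E^\circ$ normalized by $a$. Then $S\subseteq(T_1^a)^\circ$. The Borel pairs of $E^\circ$ are conjugate, and the elements of $D$ which normalize $(B_1,T_1)$ all act in the same way on $T_1$. The claims follow.

(2) Take $M=\rZ_G(S)$, with $S$ a maximal attached torus. Then $Z_M=S$ by maximality. Since $\rZ_{E^\circ}(S)$ is connected, $\pi_0\rZ_M(g)$ injects in $\pi_0E$. So $D\cap M$ is a single component, and $(g,D\cap M)$ is elliptic in $M$. By~(1) this construction is well defined up to conjugation. Conversely, if a pair is elliptic in $M$, then $Z_M$ is a maximal torus attached to its image in $G$.
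\end{proof}

The torus $Z_M$ acts on the conjugacy classes of elliptic pairs in $M$ by translating $g$, with finite stabilizers. Let $X_M$ be the set of its orbits.

\begin{lemma}
\label{lem:flip}
There is an involution of $X_M$, commuting with $F$, which exchanges the orbits on which $D$ is $\ell$-regular and the orbits containing a pair with $g$ $\ell$-regular.
\end{lemma}

\begin{proof}
Consider quadruples $(s,t,u,D')$ in which $s,t,u\in M$ commute, $s$ and $t$ are semisimple, $u$ is unipotent, and $D'$ is a component of $\rZ_M(s,t,u)$ containing a unipotent element. Call such a quadruple elliptic if $Z_M$ is maximal among the tori of $\rZ_M(s,t,u)$ centralized by an element of $D'$. These notions are symmetric in $s$ and $t$.

To a quadruple we associate the pair $(su,D)$, where $D$ is the component of $E=\rZ_M(su)$ containing $tD'$. By the Jordan decomposition, every pair is obtained in this way.

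\emph{The quadruple is elliptic if and only if the pair is.} A torus centralized by $t$ and by an element of $D'$ is attached to the pair. Conversely, let $y\in D'$ be unipotent. By~\cite[Theorem~7.2]{St}, $a=ty$ normalizes a Borel subgroup $B_1$ of $E^\circ$. So do $t$ and $y$, which are powers of $a$. Let $\overline T$ be the maximal torus quotient of $B_1$. Since $t$ is semisimple, a maximal torus $T'$ of $B'=\rZ_{B_1}(t)^\circ$ maps bijectively to $(\overline T{}^t)^\circ$. Some $y'\in yB'\subseteq D'$ normalizes $T'$, and its fixed points in $T'$ have the same dimension as $\overline T{}^a$. We conclude by Lemma~\ref{lem:pairs}(1).

\emph{An elliptic pair determines the quadruple, up to conjugation and translation of $t$ by $Z_M$.} The group $E^\circ$ is solvable, since otherwise the sum of the positive coroots of its reductive quotient would be fixed by $a$, contrary to ellipticity. Let $R$ be its unipotent radical. The element $a$ has finitely many fixed points on the torus $E^\circ/RZ_M$. So any $a'=t'y'$ in $D$ is $E^\circ$-conjugate to an element of $aRZ_M$, and we may assume that $a'\in aR$. Then $t'\in tR$ and $y'\in yR$. The semisimple elements of $tR$ are conjugate under $R$, so we may assume that $t'=t$. Then $y'\in y\,\rZ_R(t)$, and $\rZ_R(t)$ is connected, so $y'\in D'$.

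Thus $X_M$ is the set of elliptic quadruples modulo conjugation and translation of $s$ and $t$ by $Z_M$. The component $D$ is $\ell$-regular if and only if it contains an $\ell$-regular element. By the previous paragraph, this holds if and only if $tZ_M$ contains an $\ell$-regular element. Similarly, the orbit contains a pair with $g$ $\ell$-regular if and only if $sZ_M$ contains an $\ell$-regular element. The desired involution exchanges $s$ and $t$.
\end{proof}

\begin{proposition}
\label{prop:classes}
Let $x(M)$ be the number of $F$-stable elements of $X_M$ on which $D$ is $\ell$-regular. Then
\[
n^\orb(G)=\bigl\langle\,|Z_M^F|\cdot x(M)\bigr\rangle_G,\qquad n^\reg(G)=\bigl\langle\,|Z_M^F|_{\ell'}\cdot x(M)\bigr\rangle_G.
\]
\end{proposition}

\begin{proof}
Let $f(M)$ be the number of $F$-stable classes of elliptic pairs in $M$ satisfying one of the two regularity conditions. By Lemma~\ref{lem:pairs}(2), Burnside's formula and~\eqref{eqn:Lang}, the corresponding number for $G$ is $\langle f\rangle_G$.

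An $F$-stable $Z_M$-orbit is a quotient of $Z_M$ by a finite subgroup, so it has $|Z_M^F|$ fixed points by Lang's theorem. This gives the first formula. If such an orbit contains classes with $g$ $\ell$-regular, these form a single orbit under the $\ell$-regular elements of $Z_M$, and $|Z_M^F|_{\ell'}$ of them are fixed. By Lemma~\ref{lem:flip} there are $x(M)$ such orbits, which gives the second formula.
\end{proof}

\subsection{Counting equivariant objects}

Fix an embedding $\bk^\times\subset\bC^\times$. Let $\Gamma$ be a finite group with an automorphism $F$, and let $\Gamma\rtimes\langle F\rangle$ act on a semisimple $\bk$-linear category $\cD$ with finite-dimensional morphism spaces. Assume that the orbits on simple objects are finite, and that each element of $\Gamma F$ fixes finitely many simple objects. Let $v\in\Gamma$ and $F'\in\Gamma F$ commute, and let $C$ be a simple object fixed by both. Then $F'$ acts on the line $\Hom(v^*C,C)$ by a scalar, which we denote by $\kappa_C(v,F')\in\bC^\times$.

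\begin{lemma}
\label{lem:count}
The number of $F$-stable simple objects in the category $\cD^\Gamma$ of $\Gamma$-equivariant objects is
\[
\frac1{|\Gamma|}\sum_{(v,F')}\ \sum_C\kappa_C(v,F'),
\]
where $(v,F')$ runs over the commuting pairs with $v$ $\ell$-regular, and $C$ runs over the simple objects fixed by $v$ and $F'$.
\end{lemma}

\begin{proof}
For $v$ $\ell$-regular and $C$ fixed by $v$, let $\mathbb L_{v,C}$ be the complex line associated with the $\bk^\times$-torsor of isomorphisms $v^*C\to C$. For $X\in\cD^\Gamma$, each such isomorphism defines an operator on $\Hom(C,X)$, and the Brauer traces of these operators define an element of $\mathbb L_{v,C}$. We obtain an $F$-equivariant map
\[
K_0(\cD^\Gamma)\otimes\bC\to\Bigl(\bigoplus_{v,C}\mathbb L_{v,C}\Bigr)^\Gamma.
\]
For each orbit of simple objects, the corresponding part of $\cD^\Gamma$ is the category of modules over a twisted group algebra of a stabilizer. So the map is an isomorphism, by Brauer's theorem for a central extension of this stabilizer. It remains to take the trace of $F$ on both sides. On the right it is the average of the traces of the elements of $\Gamma F$.
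\end{proof}

\begin{lemma}
\label{lem:torus}
Let $\tilde v$ and $\tilde F$ be commuting transformations of a torus $Z$. Assume that $\tilde v$ is $\ell$-regular and is a translate of an automorphism $v$, and that $\tilde F$ is a translate of a Frobenius morphism $F$. Then the sum over the Kummer sheaves fixed by $\tilde v$ and $\tilde F$ satisfies
\[
\sum_\cK\kappa_\cK(\tilde v,\tilde F)=\frac{|Z^{\tilde v,\tilde F}|}{|((Z^v)^\circ)^F|_\ell}.
\]
\end{lemma}

\begin{proof}
By Lang's theorem we can take a fixed point of $\tilde F$ as the origin. Then $\tilde F=F$, and $\tilde v(z)=z_0v(z)$ with $z_0\in Z^F$. The $F$-stable Kummer sheaves correspond to the characters $\chi$ of $Z^F/Z^F_\ell$. Such a sheaf is fixed by $\tilde v$ if and only if $\chi\circ v=\chi$, and then $\kappa_\cK=\chi(z_0)^{\pm1}$, with a sign independent of $\chi$. So the sum is the number of fixed points of $\tilde v$ on $Z^F/Z^F_\ell$.

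On the other factor $Z^F_\ell$ of $Z^F$, the transformation $\tilde v$ has a fixed point because it is $\ell$-regular. Hence it has exactly $|(Z^F_\ell)^v|$ fixed points there. This number equals $|((Z^v)^\circ)^F|_\ell$, because $\pi_0(Z^v)$ is killed by the order of $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

For a Levi subgroup $L$, set $N=\rN_G(L)$. Let $\fC_L^\ch$ be the set $\fC_L$ of case~(I), for $H=G$. Let $\fC_L^\orb$ be the set of simple $N$-equivariant sheaves on $L$ whose underlying sheaf is a sum of cuspidal orbital sheaves. By Theorem~\ref{thm:series}(3), the simple character sheaves correspond to $\bigsqcup_L\fC_L^\ch$.

Likewise, the orbital sheaves correspond to $\bigsqcup_L\fC_L^\orb$. To see this, apply case~(II) of the same theorem to the groups $H=\rZ_G(s)$, for $s$ semisimple. The Levi subgroups $L'$ of $H^\circ$ correspond to the Levi subgroups $L$ of $G$ in which $s$ is isolated, via $L=\rZ_G(Z_{L'})$ and $L'=\rZ_L(s)^\circ$. We have $\rN_H(L')=N\cap H$, and the two notions of cuspidality agree by Proposition~\ref{prop:cusp}(2). Both correspondences commute with $F$.

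Let $L$ be $F$-stable, with derived subgroup $L_1$, and let $\Omega$ be the finite group $Z_L\cap L_1$. Up to a universal homeomorphism, $Z_L\times L_1\to L$ is a Galois covering with group $\Omega$. For $\bullet\in\{\ch,\orb\}$, let $\cD^\bullet$ be the semisimple category of $L$-equivariant perverse sheaves on $Z_L\times L_1$ with simple objects $\cK\boxtimes C_1$. Here $C_1$ is one of the finitely many simple cuspidal sheaves on $L_1$, and $\cK$ is a shifted Kummer sheaf if $\bullet=\ch$, and a skyscraper sheaf if $\bullet=\orb$. The group $\Gamma=\Omega\rtimes W_G(L)$ acts on $\cD^\bullet$. By descent and Clifford's theorem, $\fC_L^\bullet$ is the set of simple objects of $(\cD^\bullet)^\Gamma$.

For $v\in W_G(L)^F$, put
\[
t^\bullet(L,v)=\frac1{|\Omega|}\sum_{(\tilde v,\tilde F)}\ \sum_C\kappa_C(\tilde v,\tilde F).
\]
Here $\tilde v\in\Omega v$ is $\ell$-regular, $\tilde F\in\Omega F$ commutes with $\tilde v$, and $C$ runs over the simple objects of $\cD^\bullet$ fixed by both. Lemma~\ref{lem:count} and~\eqref{eqn:Lang} give
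\begin{equation}
\label{eqn:sumt}
n^\bullet(G)=\sum_{L=F(L)}\frac{|L^F|}{|G^F|}\sum_{v\in W_G(L)^F}t^\bullet(L,v).
\end{equation}
The group $\Gamma\rtimes\langle F\rangle$ acts diagonally on $Z_L\times L_1$, so $\kappa_{\cK\boxtimes C_1}=\kappa_\cK\kappa_{C_1}$. For skyscraper sheaves we have $\kappa_\cK=1$, so that $\sum_\cK\kappa_\cK=|Z_L^{\tilde v,\tilde F}|$. By Lemma~\ref{lem:torus} we deduce that
\begin{equation}
\label{eqn:compare}
t^\ch(L,v)=t^\orb(L,v)\big/\,|((Z_L^v)^\circ)^F|_\ell.
\end{equation}

For each $(L,v)$ there is a unique Levi subgroup $M\supseteq L$ such that $v\in W_M(L)$ and $(Z_L^v)^\circ=Z_M$, namely $M=\rZ_G((Z_L^v)^\circ)$. It is $F$-stable, and $t^\bullet(L,v)$ is the same whether it is computed in $G$ or in $M$. So~\eqref{eqn:sumt} can be rewritten as $n^\bullet(G)=\langle e^\bullet\rangle_G$, where
\[
e^\bullet(M)=\sum_{L=F(L)\subseteq M}\frac{|L^F|}{|M^F|}\sum_{\substack{v\in W_M(L)^F\\ (Z_L^v)^\circ=Z_M}}t^\bullet(L,v)
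\]
depends only on $(M,F)$. The first formula of Proposition~\ref{prop:classes} holds for all $(G,F)$, so we must have $e^\orb(M)=|Z_M^F|\cdot x(M)$. By~\eqref{eqn:compare},
\[
e^\ch(M)=e^\orb(M)\big/\,|Z_M^F|_\ell=|Z_M^F|_{\ell'}\cdot x(M).
\]
The second formula of Proposition~\ref{prop:classes} now gives $n^\ch(G)=n^\reg(G)$. \qed

\section{Two examples}

\subsection{The group $\mathrm{SL}_2$ for $\ell=2$}
\label{ss:SL2}

Let $G=\mathrm{SL}_2$ over $\mathbb F_q$, with $q$ odd, and let $\ell=2$. There are two simple equivariant perverse sheaves on $\cU_G$. The series of $T$ contains only one of them, since $\bk[W]$ has a single simple module. The other one, $C$, is cuspidal. So there are two simple cuspidal character sheaves, namely $C$ and its translate $C'$ by $-1$.

Each pair $\{\cK,\cK^{-1}\}$ of Kummer sheaves on $T$ gives a series with one element. It is $F$-stable if and only if the order of $\cK$, which is odd, divides $q-1$ or $q+1$. Hence
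\[
n^\ch(G)=3+\frac{(q-1)_{2'}-1}{2}+\frac{(q+1)_{2'}-1}{2}.
\]
This is indeed the number of classes of elements of odd order in $\mathrm{SL}_2(\mathbb F_q)$: three of them are unipotent, and the others are regular semisimple. Note that the support of $C'$ contains no element of odd order. This is why the exchange of Lemma~\ref{lem:flip} is needed.

\subsection{The group $G_2$ in bad characteristic}

Over $\bC$ there are three classes of isolated semisimple elements, of orders $1$, $2$ and $3$. Their centralizers are $G_2$, $\mathrm{SO}_4$ and $\mathrm{SL}_3$. By~\cite{AHJR2,AHJR3}, these groups have $2$, $1$ and $2$ cuspidal pairs respectively if $\ell=2$, and $2$, $1$ and $1$ if $\ell=3$. So there are five simple cuspidal character sheaves for $\ell=2$, and four for $\ell=3$.

Let $p=3$ and $\ell=2$. There are six unipotent classes, and the nontrivial component groups are $\bZ/3\bZ$ and $\bZ/2\bZ$, see~\cite{LS}. This gives eight simple perverse sheaves on $\cU_G$. By Theorem~\ref{thm:series}, two of them belong to the series of $T$, and one to a series for each of the two Levi subgroups $\mathrm{GL}_2$. The remaining four are cuspidal. By Corollary~\ref{cor:badchar}, they are the nearby cycles of the $2+2$ complex cuspidal sheaves attached to $G_2$ and $\mathrm{SL}_3$.

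Let $p=2$ and $\ell=3$. There are five unipotent classes, and the nontrivial component groups are $\bZ/2\bZ$ and $\mathfrak S_3$. This gives seven simple perverse sheaves. Four belong to the series of $T$, and $\mathrm{GL}_2$ has no cuspidal pair. The remaining three are cuspidal, and come from the $2+1$ complex cuspidal sheaves attached to $G_2$ and $\mathrm{SO}_4$.

\begin{thebibliography}{AHJR4}

\bibitem[AHJR1]{AHJR1} P.~Achar, A.~Henderson, D.~Juteau, S.~Riche, \emph{Modular generalized Springer correspondence I: the general linear group}, J. Eur. Math. Soc. 18 (2016).

\bibitem[AHJR2]{AHJR2} P.~Achar, A.~Henderson, D.~Juteau, S.~Riche, \emph{Modular generalized Springer correspondence II: classical groups}, J. Eur. Math. Soc. 19 (2017).

\bibitem[AHJR3]{AHJR3} P.~Achar, A.~Henderson, D.~Juteau, S.~Riche, \emph{Modular generalized Springer correspondence III: exceptional groups}, Math. Ann. 369 (2017).

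\bibitem[AHJR4]{AHJR4} P.~Achar, A.~Henderson, D.~Juteau, S.~Riche, \emph{Modular generalized Springer correspondence: an overview}, arXiv:1510.08962.

\bibitem[ACR]{ACR} A.-M.~Aubert, D.~Ciubotaru, B.~Romano, \emph{A nonabelian Fourier transform for tempered unipotent representations}, Compos. Math. 161 (2025).

\bibitem[BY]{BY} R.~Bezrukavnikov, A.~Yom Din, \emph{On parabolic restriction of perverse sheaves}, Publ. Res. Inst. Math. Sci. 57 (2021).

\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[DL]{DL} P.~Deligne, G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[Et]{Et} A.~Eteve, \emph{Free monodromic Hecke categories and their categorical traces}, preprint (2024).

\bibitem[GHM]{GHM} M.~Geck, G.~Hiss, G.~Malle, \emph{Towards a classification of the irreducible representations in non-describing characteristic of a finite group of Lie type}, Math. Z. 221 (1996).

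\bibitem[GP]{GP} M.~Geck, G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Admissible modules on a symmetric space}, Ast\'erisque 173--174 (1989).

\bibitem[HS]{HS} D.~Hansen, P.~Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023).

\bibitem[He]{He} X.~He, \emph{Minimal length elements in some double cosets of Coxeter groups}, Adv. Math. 215 (2007).

\bibitem[Il]{Il} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[Ju]{Ju} D.~Juteau, \emph{Modular Springer correspondence, decomposition matrices and basic sets}, arXiv:1410.1471.

\bibitem[LS]{LS} M.~Liebeck, G.~Seitz, \emph{Unipotent and nilpotent classes in simple algebraic groups and Lie algebras}, Math. Surveys Monogr. 180, Amer. Math. Soc., 2012.

\bibitem[L84]{L84} G.~Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984).

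\bibitem[L85]{L85} G.~Lusztig, \emph{Character sheaves I--V}, Adv. Math. 56, 57, 59, 61 (1985--1986).

\bibitem[L12]{L12} G.~Lusztig, \emph{On the cleanness of cuspidal character sheaves}, Mosc. Math. J. 12 (2012).

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Characteristic varieties of character sheaves}, Invent. Math. 93 (1988).

\bibitem[PR]{PR} K.~I.~Psaromiligkos, S.~Riche, \emph{On the modular generalized Springer correspondence for disconnected groups}, arXiv preprint (2025).

\bibitem[Ri]{Ri} T.~Richarz, \emph{Spaces with $\Gm$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[SGA7]{SGA7} P.~Deligne, N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[St]{St} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\end{thebibliography}

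\end{document}
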